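\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\prob}{\mathbf{P}}
\newcommand{\erw}{\mathbf{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
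\numberwithin{equation}{section}

\title{Quantum unique ergodicity for randomly perturbed quantized tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Non-selfadjoint operators; random perturbations; eigenvectors; semiclassical measures}

\begin{document}

\begin{abstract}
We determine the semiclassical measures of the eigenvectors of $p_N+\delta Q$, where $p_N$
quantizes a complex-valued function $p$ on $\T^{2d}$, $d\geq2$, and $Q$ has independent
entries. Almost surely, all eigenvectors whose eigenvalues approach a non-degenerate value $z$
have the same limit. For $\delta=N^{-\gamma}$, $\gamma>d/2$, this limit is not the Liouville
measure of $p^{-1}(z)$. It is the symplectic volume of the part of $p^{-1}(z)$ where
$\{\Rea p,\Ima p\}<0$. The Liouville measure takes over through an explicit transition at
$\delta^2N^d\log N\asymp1$. The proof rests on a theorem valid for an arbitrary deterministic
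matrix with polynomially small noise, which gives a deterministic equivalent for the
quadratic forms of the eigenvectors, with an essentially optimal error.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Toeplitz quantization associates an $N^d\times N^d$ matrix $p_N$ to each smooth function $p$ on
the torus $\T^{2d}=\R^{2d}/\Z^{2d}$. When $p$ is complex-valued, the spectrum of $p_N$ is in
general very unstable, and a tiny random perturbation spreads it over the range of $p$.
Settling a conjecture of Christiansen and Zworski \cite{ChZw10}, Vogel proved the following
Weyl law.

\begin{thm}[\cite{Vo20}]\label{thm:Vogel}
Suppose that $\mathrm{Vol}\{|p-z|^2\leq t\}=\mO(t^{\kappa})$ for some $\kappa>0$, uniformly in
$z\in\C$. Let $Q$ have independent, identically distributed entries with mean $0$, variance $1$
and finite fourth moment. Let $\delta=N^{-\gamma}/C$ with $\gamma>d/2$ and $C$ large. Then the
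empirical eigenvalue measure of $p_N+\delta Q$ converges weakly to $p_*(d\rho)$ in probability,
and almost surely if $\gamma>d/2+1$.
\end{thm}

This paper is about the eigenvectors. If $v_N$ is a normalized eigenvector whose eigenvalue
tends to $z$, then every limit of the functionals $a\mapsto v_N^*a_Nv_N$ is a probability
measure on the energy shell $p^{-1}(z)$. It is called a \emph{semiclassical measure}, and it
records where the eigenvectors lie in phase space. For $d=1$ a regular shell is a finite set.
For $d\geq2$ it is a manifold of dimension $2d-2$, and one may ask whether the eigenvectors
equidistribute on it, and for which measure.

The density of $p_*(d\rho)$ at $z$ is the total mass of the Liouville measure of $p^{-1}(z)$.
So the Weyl law suggests the Liouville measure as the answer. We show in Theorem \ref{thm:main}
that the eigenvectors do equidistribute, without exceptional subsequences, but that in the
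setting of Theorem \ref{thm:Vogel} the limit is a different measure. As an example take the
$d$-dimensional Scottish flag symbol
\[
 p(x,\xi)=\sum_{j=1}^d(\cos2\pi x_j+i\cos2\pi\xi_j),\qquad d\geq2 .
\]
For almost every $z$ in its range, the limit has density proportional to
\[
 \max\Big(0,\ \sum_{j=1}^d\sin2\pi x_j\,\sin2\pi\xi_j\Big)
\]
with respect to the Liouville measure. Half of the shell is asymptotically empty, and it is
this half that carries the left eigenvectors.

\section{Main result}\label{sec:main}

Put $h=1/(2\pi N)$ and let
\begin{equation}\label{eq:p}
 p\sim p_0+hp_1+\dots\quad\text{in }C^\infty(\T^{2d}).
\end{equation}
The quantization is recalled in Section \ref{sec:SC}. The perturbation $Q=(q_{ij})$ has
independent entries, real or complex, with
\begin{equation}\label{eq:Q}
 \erw\,q_{ij}=0,\qquad \erw|q_{ij}|^2=1,\qquad \erw|q_{ij}|^m\leq C_m\quad\text{for all }m\in\N .
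\end{equation}
The entries need not be identically distributed or have a density. Nothing is assumed about
the joint law of the matrices for different $N$. The coupling constant $\delta=\delta_N$
satisfies, for some $K>0$,
\begin{equation}\label{eq:delta}
 \delta\geq N^{-K},\qquad \delta N^{d/2}\to0,\qquad
 \pi\delta^2N^d\log N\to\tau\in[0,\infty].
\end{equation}
Since $\|Q\|$ is of order $N^{d/2}$, the second condition says that the perturbation is small.

With $\{a,c\}=\partial_\xi a\cdot\partial_xc-\partial_xa\cdot\partial_\xi c$, set
\[
 b=\frac1i\{p_0,\overline{p_0}\}=-2\{\Rea p_0,\Ima p_0\},\qquad b_\pm=\max(\pm b,0).
\]
If $z$ is a regular value of $p_0:\T^{2d}\to\C$, let $L_z$ be the Liouville measure of
$p_0^{-1}(z)$. It is normalized by
\begin{equation}\label{eq:coarea}
 \int_{\T^{2d}}a\,F(p_0)\,d\rho=\int_\C L_z(a)F(z)\,d\Rea z\,d\Ima z
\end{equation}
for continuous $a$ and for continuous $F$ supported in the set of regular values.

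We call $z\in p_0(\T^{2d})$ \emph{admissible} if it is a regular value and $L_z(\{b=0\})=0$.
If the zero set of $b$ has Lebesgue measure zero, then Sard's theorem and \eqref{eq:coarea}
show that almost every $z$ is admissible, both for the Lebesgue measure on $p_0(\T^{2d})$ and
for the Weyl measure $(p_0)_*(d\rho)$. This applies to every real analytic $p_0$ with
$b\not\equiv0$.

One has $L_z(b)=0$ (take $a=1$ in \eqref{eq:ibp} below). Hence $L_z(b_+)>0$ for admissible $z$,
and we can define the probability measure
\begin{equation}\label{eq:mu}
 \mu_{z,\tau}=
 \begin{cases}
 \tau L_z+\big(1-\tau L_z(1)\big)\dfrac{b_+L_z}{L_z(b_+)}, &\text{if }\tau L_z(1)<1,\\[2ex]
 L_z/L_z(1), &\text{if }\tau L_z(1)\geq1 .
 \end{cases}
\end{equation}

\begin{thm}\label{thm:main}
Assume \eqref{eq:p}, \eqref{eq:Q} and \eqref{eq:delta}. Then almost surely the following
holds. Let $z_0$ be admissible; if $d=1$, assume also that $\tau L_{z_0}(1)>1$. Let $v_N$, for
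$N$ in an infinite set, be normalized eigenvectors of $p_N+\delta Q$ whose eigenvalues tend to
$z_0$. Then
\[
 v_N^*a_Nv_N\longrightarrow\int a\,d\mu_{z_0,\tau}\qquad\text{for all }a\in C^\infty(\T^{2d}).
\]
\end{thm}

Applying the theorem to $\overline p$ and $Q^*$ gives the same statement for left eigenvectors,
with $b_-$ in place of $b_+$. Let $\omega$ be the symplectic form. On $p_0^{-1}(z)$ we have
$\frac12|b|L_z=|\omega^{d-1}|/(d-1)!$, so the case $\tau=0$ reads as follows.

\begin{cor}\label{cor:poly}
Let $d\geq2$ and $\delta=N^{-\gamma}$ with $\gamma>d/2$. Almost surely, for every admissible
$z_0$, the only semiclassical measure of eigenvectors with eigenvalues tending to $z_0$ is the
normalized symplectic volume of
\[
 p_0^{-1}(z_0)\cap\big\{\{\Rea p_0,\Ima p_0\}<0\big\}.
\]
\end{cor}

The probabilistic part of the proof does not use the structure of $p_N$. Let $A$ be any
$n\times n$ matrix and $\delta>0$. For $z\in\C$ put $A_z=(A-z)/\delta$ and
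\begin{equation}\label{eq:M}
 M(z)=\inf\big\{M>0;\ \tr(A_z^*A_z+M)^{-1}\leq1\big\}\in[0,n].
\end{equation}
When $M(z)>0$, the matrix
\[
 \Gamma_z=\big(A_z^*A_z+M(z)\big)^{-1}
\]
is positive, has trace one and satisfies $\Gamma_z\leq1/M(z)$. The next theorem says that the
quadratic forms of an eigenvector behave like those of a random vector with covariance
$\Gamma_z$. The number $M(z)$ plays the role of an effective dimension.

\begin{thm}\label{thm:general}
Fix $K,D>0$ and $0<\varepsilon<1$. There is an $n_0$, depending only on these numbers and on
the constants in \eqref{eq:Q}, such that the following holds for $n\geq n_0$. Let $A$ and $B$
be deterministic $n\times n$ matrices with $\|A\|\leq n^K\delta$, let $x\in\C^n$ be
deterministic, and let $Q$ satisfy \eqref{eq:Q}. Then, with probability at least $1-n^{-D}$,
every normalized eigenvector $v$ of $A+\delta Q$ whose eigenvalue $z$ has
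$M(z)\geq n^\varepsilon$ satisfies
\begin{align}
 \big|v^*Bv-\tr(B\Gamma_z)\big|&\leq n^\varepsilon\|B\|\,M(z)^{-1/2},\label{eq:que}\\
 |x^*v|^2&\leq n^\varepsilon\,x^*\Gamma_zx.\label{eq:deloc}
\end{align}
\end{thm}

For $A=0$ and complex Gaussian $Q$ the eigenvectors are uniformly distributed on the sphere,
while $M(z)=n-|z/\delta|^2$ and $\Gamma_z=1/n$. So both bounds are optimal in the bulk, up to
the factor $n^\varepsilon$.

In the setting of Theorem \ref{thm:main} we shall see that $M(z)\geq cN^{d-1}$ along the
sequence of eigenvalues. Thus, for $d\geq2$, the quantity $v_N^*a_Nv_N$ is within
$N^{-(d-1)/2+\varepsilon}$ of its deterministic equivalent. Moreover, all coordinates of $v_N$
in a deterministic orthonormal basis are at most $N^{-(d-1)/2+\varepsilon}$.

The two terms in \eqref{eq:mu} come from two groups of singular values of $p_N-z$. About
$\frac12N^{d-1}L_z(b_+)$ of them are smaller than any power of $h$, and their singular vectors
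are distributed according to $b_+L_z$. The others lie essentially above the scale $h^{1/2}$.
They can carry at most the mass $\tau L_z(1)$ of $\Gamma_z$, and whatever mass is left over
goes to the first group.

Theorem \ref{thm:general} applies to other models as well. Here is one example.

\begin{cor}\label{cor:toep}
Let $f$ be a Laurent polynomial, $T_n(f)$ its $n\times n$ Toeplitz matrix, and
$1/2<\gamma<1$. Let $Q$ satisfy \eqref{eq:Q}. There is a $c>0$ such that for all
$\varepsilon,D>0$ and large $n$, with probability at least $1-n^{-D}$, every normalized
eigenvector $v$ of $T_n(f)+n^{-\gamma}Q$ with eigenvalue within distance $cn^{1-2\gamma}$ of
$f(S^1)$ satisfies
\[
 \Big|\sum_{j\in J}|v_j|^2-\frac{|J|}n\Big|\leq n^{\gamma-1+\varepsilon}
 \qquad\text{for all intervals }J\subset\{1,\dots,n\}.
\]
\end{cor}

Our results have some limitations. We need all moments of the noise, whereas Theorem
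\ref{thm:Vogel} needs four, and we do not treat super-polynomially small $\delta$. For $d=1$
and $\tau L_{z_0}(1)<1$ the effective dimension stays bounded, and we make no claim. We do not
count the eigenvalues in the region of Corollary \ref{cor:toep}.

\subsection{Related results}
Probabilistic Weyl laws go back to Hager and Sj\"ostrand \cite{HaSj08}. Theorem
\ref{thm:Vogel} has been extended to K\"ahler manifolds by Oltman \cite{Ol23}, to rough symbols
by No\"el \cite{No26}, and to random potentials by Bertoni \cite{Be26}. Nonnenmacher and Vogel
\cite{NoVo21} found the local eigenvalue statistics of one-dimensional operators. These works
concern eigenvalues. It is known that quasimodes exist at the points where $b>0$, see
\cite{BoUr03,DSZ04}, but this does not determine the distribution of the eigenvectors.

The closest work on eigenvectors under small noise is that of Basak, Vogel and Zeitouni
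\cite{BVZ23}. For banded Toeplitz matrices with coupling $n^{-\gamma}$, $\gamma>1$, they proved
localization on sets of size $n/\log n$, using a Grushin problem of bounded size. Corollary
\ref{cor:toep} shows the opposite behaviour for $\gamma<1$.

For noise of norm of order one, Rudelson and Vershynin \cite{RuVe15} proved delocalization for
centred matrices. Cipolloni, Erd\H{o}s, Henheik and Schr\"oder \cite{CEHS24} proved quantum
unique ergodicity, with optimal speed, for the bulk singular vectors of $A+n^{-1/2}Q$ with
bounded $A$. Gaussian fluctuations in the centred complex case are studied in \cite{DYYY24}.
Theorem \ref{thm:general} allows the noise to be smaller than $A$ by any power of $n$, and it
imposes no regularity on the singular values of $A-z$. The equation defining $M(z)$ is the
usual one for deformed Ginibre matrices, see for instance \cite{MaOs23}.

Several ideas in our proof come from earlier work. We discretize the spectral parameter and
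pass to a rectangular matrix, in the spirit of \cite{RuVe15}. Controlling eigenvectors through
a trace with two resolvents and two observables is the strategy of \cite{CES21}. The process of
Section \ref{sec:process} adds one row at a time and shifts a spectral parameter to compensate.
In this it resembles the barrier method of \cite{BSS12,SrVe13} and the random characteristics
of \cite{SoWa19}. On the semiclassical side, the level structure of $P^*P$ near a symplectic
characteristic set is classical \cite{MeSj78,BoGu81}, and our trace identity is of
Helton--Howe type \cite{HeHo73}. We give a direct proof of what we need, which allows $b$ to
change sign.

\subsection{Outline of this paper}
Section \ref{sec:SC} recalls the calculus on the torus. In Section \ref{sec:trace} we compute
the traces that describe $\Gamma_z$ for $A=p_N$. Section \ref{sec:process}, which is
independent of the previous two, studies the kernel of a rectangular random matrix with
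arbitrary mean. Theorem \ref{thm:general} and Corollary \ref{cor:toep} are proved in Section
\ref{sec:PRM}, and Theorem \ref{thm:main} in Section \ref{sec:WC}. Appendix \ref{app} contains
a standard singular value bound.

\subsection{Notation}
The Euclidean norm of a vector is $|v|$. The operator, Hilbert--Schmidt and trace norms are
$\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\tr}$. Constants $c,C>0$ may change from line to
line. An event holds \emph{with overwhelming probability} if its complement has probability
$\mO(n^{-D})$ for every $D$, uniformly in all deterministic matrices and vectors involved.

We write $Z=\mO_*(r)$ if $(\erw|Z|^m)^{1/m}\leq C_m'r$ for all $m\in\N$. By H\"older's
inequality such bounds can be multiplied. If the entries of a vector $q$ are independent and
satisfy \eqref{eq:Q}, then for deterministic $x$ and $Y$
\begin{equation}\label{eq:HW}
 x^*q=\mO_*(|x|),\qquad q^*Yq-\tr Y=\mO_*(\|Y\|_{\HS}).
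\end{equation}
These are Rosenthal's inequality and \cite[Lemma B.26]{BaSi10}.

\section{Semiclassical calculus}\label{sec:SC}

The matrix $a_N$ is the restriction of the Weyl quantization $a^w(x,hD_x)$ to the
$N^d$-dimensional space of distributions that are $\Z^d$-periodic in position and in frequency.
We use the following facts, see \cite{ChZw10,Vo20,Zw12}. They hold uniformly for symbols in a
bounded subset of $C^\infty(\T^{2d})$:
\begin{gather}
 \|a_N\|=\mO(1),\qquad a_N^*=\overline a_N,\qquad
 \tr a_N=N^d\int a\,d\rho+\mO(h^\infty),\label{eq:sc1}\\
 a_Nc_N=(a\#c)_N,\qquad a\#c=ac+\frac h{2i}\{a,c\}+\mO_{C^\infty}(h^2).\label{eq:sc2}
\end{gather}
Moreover $a\#c=\mO(h^\infty)$ outside any fixed neighbourhood of $\supp a\cap\supp c$, and the
quantizations of the characters $\e^{2\pi il\cdot\rho}$, $l\in\Z^{2d}$, are unitary.

We also use the coherent states $\varphi_\rho\in\C^{N^d}$ and the anti-Wick quantization
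\[
 T(a)=N^d\int_{\T^{2d}}a(\rho)\,\varphi_\rho\varphi_\rho^*\,d\rho ,
\]
see \cite{BoDB96}. They satisfy $T(1)=1$ and, for smooth $a$, uniformly in $\rho$,
\begin{equation}\label{eq:sc3}
 T(a)=a_N+\mO(h),\qquad \varphi_\rho^*a_N\varphi_\rho=a(\rho)+\mO(h).
\end{equation}
The map $T$ preserves positivity. For continuous $F>0$ we have
\begin{equation}\label{eq:jensen}
 T(F)^{-1}\leq T(1/F),
\end{equation}
because the block matrix $\left(\begin{smallmatrix}T(F)&1\\1&T(1/F)\end{smallmatrix}\right)$ is
an integral of nonnegative matrices.

Let $P=p_N-z$, with $z$ in a bounded set. By \eqref{eq:sc2}, $[P,P^*]=hb_N+\mO(h^2)$. This
confines the singular vectors belonging to small singular values.

\begin{lem}\label{lem:micro}
Let $\sigma=o(h)$, and let $\chi$ be real, smooth and supported in $\{b>0\}$. If $PP^*f=t^2f$
with $|f|=1$ and $t^2\leq\sigma$, then $|\chi_Nf|=\mO(h^\infty)$, uniformly in $f$. The same
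holds for eigenvectors of $P^*P$ if $\chi$ is supported in $\{b<0\}$.
\end{lem}

\begin{proof}
The second statement is the first one for $P^*$. Choose a real cutoff $\psi$ supported in
$\{b>0\}$ and equal to $1$ near $\supp\chi$. We drop the subscript $N$. Near $\supp\chi$ the
function $b$ agrees with a strictly positive smooth function on the torus. So \eqref{eq:sc3}
gives
\[
 |P^*\chi f|^2\geq(\chi f)^*[P,P^*]\chi f\geq ch|\chi f|^2-\mO(h^\infty).
\]
On the other hand $[P,\chi^2]=2[P,\chi]\chi+[\chi,[P,\chi]]$, and therefore
\begin{align*}
 |\chi P^*f|^2&=t^2|\chi f|^2+f^*[P,\chi^2]P^*f\\
 &\leq t^2|\chi f|^2+Ch|\psi f|\,|\chi P^*f|+Ch^2|\psi f|^2+\mO(h^\infty).
\end{align*}
Also $|P^*\chi f|\leq|\chi P^*f|+Ch|\psi f|+\mO(h^\infty)$. Together these estimates give
\[
 (ch-4\sigma)|\chi f|^2\leq Ch^2|\psi f|^2+\mO(h^\infty).
\]
Iterating with nested cutoffs, we gain a factor $h$ at each step.
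\end{proof}

\section{Small singular values and trace asymptotics}\label{sec:trace}

In this section $z_0$ is admissible and $z=z_N\to z_0$, as $N\to\infty$ along some infinite
set. We write $L=L_{z_0}$, $g=|p_0-z|^2$ and
\[
 H=P^*P,\qquad \widetilde H=PP^*,\qquad R(s)=(H+s)^{-1},\qquad
 \widetilde R(s)=(\widetilde H+s)^{-1}.
\]
Choose orthonormal bases with $Pe_j=t_jf_j$ and $P^*f_j=t_je_j$, where $t_j\geq0$. Our aim is
the following formula.

\begin{prop}\label{prop:trace}
Let $s=s_N\to0$, with $s\geq h^K$ for some $K$. Then for all $a\in C^\infty(\T^{2d})$
\[
 N^{-d}\tr\big(a_NR(s)\big)=\pi L(a)\log\frac1{s+h}+\pi L(ab_+)\frac hs
 +o\Big(\log\frac1{s+h}+\frac hs\Big).
\]
\end{prop}

\subsection{Above the scale $h$}
The function $w\mapsto L_w(a)$ is continuous near $z_0$. By \eqref{eq:coarea}, as $s\to0$ and
$z\to z_0$,
\begin{equation}\label{eq:int}
 \int\frac{a\,d\rho}{g+s}=\big(\pi L(a)+o(1)\big)\log\frac1s,\qquad
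 \int\frac{s\,a\,d\rho}{(g+s)^2}=\pi L(a)+o(1).
\end{equation}
We have $H=T(g)+\mO(h)$ and $\varphi_\rho^*H\varphi_\rho=g(\rho)+\mO(h)$. Put $s_0=C_0h$ with
$C_0$ large. For $s\geq s_0$, \eqref{eq:jensen} and the Cauchy--Schwarz inequality give
\[
 R(s)\leq T\Big(\frac1{g+s/2}\Big),\qquad
 \varphi_\rho^*R(s)\varphi_\rho\geq\frac{|\varphi_\rho|^4}{\varphi_\rho^*(H+s)\varphi_\rho}
 \geq\frac{1-\mO(h)}{g(\rho)+2s}.
\]
By \eqref{eq:sc3}, $\tr(T(a)T(F))=N^d\int(a+\mO(h))F\,d\rho$ for smooth $a$ and continuous $F$.
Hence, for smooth $a\geq0$ and uniformly for $s\geq s_0$,
\begin{equation}\label{eq:twosided}
 \int\frac{a\,d\rho}{g+2s}-o(1)\leq N^{-d}\tr\big(T(a)R(s)\big)
 \leq\int\frac{a\,d\rho}{g+s/2}+o(1).
\end{equation}
In particular,
\begin{equation}\label{eq:log}
 N^{-d}\tr\big(T(a)R(s)\big)=\big(\pi L(a)+o(1)\big)\log\frac1s
 \qquad\text{if } s_0\leq s\to0 .
\end{equation}
Next, $\one_{[0,s]}(H)\leq6s(R(s)-R(2s))$. Apply \eqref{eq:twosided} at $s$ and at $2s$, and use
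the second part of \eqref{eq:int}. This yields
\begin{gather}
 \#\{j;\ t_j^2\leq s\}\leq CN^d(s+h)\qquad\text{for all } s\geq0,\label{eq:count}\\
 \limsup_{N\to\infty}\frac{\tr\big(T(a)\one_{[0,s_0]}(H)\big)}{hN^d}\leq CL(a)
 \qquad\text{for smooth }a\geq0,\label{eq:ac}
\end{gather}
with $C$ independent of $a$. All of this holds for $\widetilde H$ as well.

\subsection{Below the scale $h$}
For $\sigma\leq s_0$ define a positive measure on the torus by
\[
 \nu_\sigma(a)=(hN^d)^{-1}\tr\big(T(a)\one_{[0,\sigma]}(H)\big).
\]
Define $\widetilde\nu_\sigma$ in the same way from $\widetilde H$. By \eqref{eq:ac}, every weak
limit of these measures is at most $CL$. Since $z_0$ is admissible, no such limit charges
$\{b=0\}$.

\begin{lem}\label{lem:small}
If $h^K\leq\sigma=o(h)$ for some $K$, then $\nu_\sigma\rightharpoonup\pi b_+L$.
\end{lem}

\begin{proof}
1. We claim that, for every $K\geq2$ and every $\sigma=o(h)$,
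\begin{equation}\label{eq:gap}
 \#\{j;\ h^K<t_j^2\leq\sigma\}=o(hN^d).
\end{equation}
Let $j$ belong to this set. If $\chi$ is supported in $\{b<0\}$, then $\chi_Ne_j=\mO(h^\infty)$
by Lemma \ref{lem:micro}. If $\chi$ is supported in $\{b>0\}$, the same lemma applied to $f_j$,
with a slightly larger cutoff, gives $\chi_Ne_j=t_j^{-1}\chi_NP^*f_j=\mO(h^\infty)$. In both
cases $e_j^*T(\chi^2)e_j=\mO(h)$. So every weak limit of $\nu_\sigma-\nu_{h^K}$ is carried by
$\{b=0\}$, and hence vanishes. This proves \eqref{eq:gap}. It follows that we need only treat
$\sigma=h^2$.

2. Put $s=h^{3/2}$. Then
\begin{equation}\label{eq:smooth}
 \|sR(s)-\one_{[0,h^2]}(H)\|_{\tr}=o(hN^d),
\end{equation}
and likewise for $\widetilde H$. Indeed, by \eqref{eq:count} the eigenvalues $t_j^2\leq h^2$
contribute $\mO(h^{3/2}N^d)$. Those in $(h^2,h^{5/4}]$ contribute $o(hN^d)$ by \eqref{eq:gap}.
The remaining ones contribute at most $\sum s/t_j^2=\mO(h^{5/4}N^d)$, by a dyadic decomposition
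and \eqref{eq:count}.

3. Let $W_s=P^*\widetilde R(s)=R(s)P^*$. Then $sR(s)=1-W_sP$ and $s\widetilde R(s)=1-PW_s$, so
\begin{equation}\label{eq:index}
 \tr\big(a_N(sR(s)-s\widetilde R(s))\big)=\tr\big([a_N,P]W_s\big).
\end{equation}
Fix a small $\alpha>0$. Splitting the sum at $t_j^2=h$ and using \eqref{eq:count}, we get
\[
 \|W_s-W_\alpha\|_{\tr}\leq\sum_j\frac{t_j}{t_j^2+s}\,\frac\alpha{t_j^2+\alpha}
 \leq CN^d\big(h^{1/4}+\alpha^{1/2}\big).
\]
By \eqref{eq:sc2}, $[a_N,P]=\frac hi\{a,p_0\}_N+\mO(h^2)$, and $W_\alpha$ is the quantization of
$\overline{(p_0-z)}/(g+\alpha)$ up to $\mO_\alpha(h)$. Thus the right hand side of
\eqref{eq:index}, divided by $hN^d$, equals
\begin{equation}\label{eq:ibp}
 \frac1i\int\{a,p_0\}\frac{\overline{p_0-z}}{g+\alpha}\,d\rho
 =\int ab\,\frac\alpha{(g+\alpha)^2}\,d\rho
\end{equation}
up to an error $\mO(\alpha^{1/2})+o(1)$. The identity \eqref{eq:ibp} follows from
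$\int\{a,p_0\}F\,d\rho=\int a\{p_0,F\}\,d\rho$ and
$\partial_{\overline w}\big(\overline w/(|w|^2+\alpha)\big)=\alpha/(|w|^2+\alpha)^2$.
Let $N\to\infty$ and then $\alpha\to0$. By \eqref{eq:int} and \eqref{eq:smooth},
\[
 \nu_{h^2}-\widetilde\nu_{h^2}\rightharpoonup\pi bL .
\]

4. Let $(\nu,\widetilde\nu)$ be a weak limit of $(\nu_{h^2},\widetilde\nu_{h^2})$ along a
subsequence. Neither measure charges $\{b=0\}$. By Lemma \ref{lem:micro}, $\nu$ is therefore
carried by $\{b>0\}$ and $\widetilde\nu$ by $\{b<0\}$. Since $\nu-\widetilde\nu=\pi bL$, we
conclude that $\nu=\pi b_+L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
We may assume $a\geq0$ and $K\geq2$. We may also replace $a_N$ by $T(a)$, since the error is
$\mO(h)\tr R(s)$ and is controlled by the case $a=1$. Passing to subsequences, we have either
$s\geq s_0$ for all $N$ or $s<s_0$ for all $N$. In the first case $h/s=\mO(1)$, and the claim
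is \eqref{eq:log}.

In the second case $R(s_0)$ gives the logarithmic term, by \eqref{eq:log}. The remainder is
\[
 R(s)-R(s_0)=\phi(H),\qquad \phi(x)=\frac{s_0-s}{(x+s)(x+s_0)} .
\]
Let $\sigma=h(\log N)^{-1/2}$. By \eqref{eq:count}, the eigenvalues of $H$ above $\sigma$
contribute $\mO(N^dh/\sigma)=o(N^d\log N)$ to $\tr(T(a)\phi(H))$. By \eqref{eq:gap}, those in
$(h^{K+1},\sigma]$ contribute $o(hN^d/s)$. For $x\leq h^{K+1}$ we have
$\phi(x)=s^{-1}(1+\mO(h))+\mO(1/h)$. By Lemma \ref{lem:small}, these eigenvalues contribute
$(\pi L(ab_+)+o(1))hN^d/s+\mO(N^d)$.
\end{proof}

\section{A covariance process}\label{sec:process}

The following proposition is the core of the paper. It needs no bound on $A$.

\begin{prop}\label{prop:kernel}
Fix $\varepsilon>0$, let $n^\varepsilon\leq k<n$ and put $m=n-k$. Let $A$ be a deterministic
$m\times n$ matrix, and let $Q$ be an $m\times n$ matrix satisfying \eqref{eq:Q}. Let
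$\kappa_0>0$ be the unique number for which $\Gamma_0=(A^*A+\kappa_0)^{-1}$ has trace one. Let
$B$ be deterministic and Hermitian, with $\tr(B\Gamma_0)=0$. Then, with overwhelming
probability, the orthogonal projection $\Pi$ onto $\ker(A+Q)$ satisfies
\[
 \|\Pi B\Pi\|_{\HS}\leq3k\,\|\Gamma_0^{1/2}B\Gamma_0^{1/2}\|_{\HS}.
\]
\end{prop}

We reveal the rows of $Q$ one at a time, in random order. This produces a sequence of matrices
$\Gamma$ leading from $\Gamma_0$ to a multiple of $\Pi$. We show that $\tr\Gamma$ and
$\tr(B\Gamma)$ hardly move along the way, and that $\tr(B\Gamma B\Gamma)$ hardly increases.

\subsection{The states}
Denote the rows of $A$ and $Q$ by $a_i^*$ and $q_i^*$. A \emph{state} consists of a number
$\kappa>0$, a set $U\subset\{1,\dots,m\}$ of unrevealed rows, and the values of $q_i$ for
$i\notin U$. Put
\[
 \cK=\{v\in\C^n;\ (a_i+q_i)^*v=0\text{ for all }i\notin U\}.
\]
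Let $\Gamma$ be the inverse of the compression of $\kappa+\sum_{i\in U}a_ia_i^*$ to $\cK$,
extended by zero on $\cK^\perp$. Then $0\leq\Gamma\leq1/\kappa$. For $i\in U$ set
\[
 f_i=\Gamma^{1/2}a_i,\qquad \theta_i=1-|f_i|^2,\qquad \beta_i=\theta_i/\kappa ,
\]
and let $u=\tr\Gamma-1$. If $\Pi_\cK$ is the orthogonal projection onto $\cK$, then by
definition
\begin{equation}\label{eq:frame}
 \sum_{i\in U}f_if_i^*=\Pi_\cK-\kappa\Gamma .
\end{equation}
In particular $0<\theta_i\leq1$. Testing \eqref{eq:frame} on $f_i$ gives
\begin{equation}\label{eq:fGf}
 \kappa\,f_i^*\Gamma f_i\leq\theta_i(1-\theta_i).
\end{equation}
If $\dim\cK=k+|U|$, then the trace of \eqref{eq:frame} gives
\begin{equation}\label{eq:dim}
 \sum_{i\in U}\theta_i=\kappa(1+u)-k .
\end{equation}

We call a state \emph{regular} if
\[
 \dim\cK=k+|U|,\qquad \kappa\geq k/2,\qquad |u|\leq\kappa^{-3/4}.
\]
The initial state, with $U=\{1,\dots,m\}$ and $\kappa=\kappa_0$, has $u=0$ and is regular by
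\eqref{eq:dim}. For large $n$, a regular state satisfies
\begin{equation}\label{eq:reg}
 \sum_{i\in U}\theta_i\leq\frac32\kappa,\qquad \beta_i\leq\frac1\kappa,\qquad
 \|\Gamma\|_{\HS}^2\leq\frac{1+u}\kappa\leq\frac2\kappa .
\end{equation}

\subsection{One step}
A step with index $i\in U$ replaces $\kappa$ by $\kappa-\theta_i$, removes $i$ from $U$, and
reveals $q_i$. In this subsection the regular state and the index $i$ are fixed, and
expectations are taken over $q_i$. We write $a,q,f,\theta,\beta$ without the subscript.

Lowering $\kappa$ turns $\Gamma$ into $\Gamma S$, where $S=(1-\theta\Gamma)^{-1}$ and
$\|S-1\|\leq2\beta$. Put
\begin{gather*}
 \tilde f=Sf,\qquad w=S\Gamma^{1/2}q,\qquad \tilde\theta=1-f^*Sf,\\
 \zeta=q^*\Gamma Sa,\qquad \gamma=q^*\Gamma Sq,\qquad
 \Delta=|1+\zeta|^2+\tilde\theta(\gamma-1).
\end{gather*}
By the Sherman--Morrison formula, deleting the term $aa^*$ turns $\Gamma S$ into
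\[
 \Gamma'=\Gamma S+\tilde\theta^{-1}\Gamma Saa^*S\Gamma .
\]
For $r=a+q$ one computes
\[
 \Gamma'r=\Gamma^{1/2}\big(w+\tilde\theta^{-1}(1+\overline\zeta)\tilde f\big),\qquad
 r^*\Gamma'r=\Delta/\tilde\theta .
\]
Suppose that $\Delta>0$. Then the constraint $r^*v=0$ lowers $\dim\cK$ by one, and it turns
$\Gamma'$ into $\Gamma'-\Gamma'rr^*\Gamma'/(r^*\Gamma'r)$. Expanding, we find that the new
matrix is $\Gamma+\Gamma^{1/2}D\Gamma^{1/2}$, where
\begin{equation}\label{eq:D}
 D=\theta\Gamma S+V\cC V^*,\qquad V=(\tilde f,\ w),\qquad
 \cC=\frac1\Delta\begin{pmatrix}\gamma-1&-1-\overline\zeta\\-1-\zeta&-\tilde\theta\end{pmatrix}.
\end{equation}
Here $V$ is an $n\times2$ matrix. Note that $\det\cC=-1/\Delta$.

From \eqref{eq:HW}, \eqref{eq:fGf} and \eqref{eq:reg} we get
\begin{equation}\label{eq:small}
 \tilde\theta=\theta(1+\mO(\beta)),\qquad \zeta=\mO_*(\beta^{1/2}),\qquad
 \gamma-1=u+\phi+\mO(\beta),
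\end{equation}
where $\zeta$ and $\phi=\gamma-\erw\gamma=\mO_*(\kappa^{-1/2})$ have mean zero. Hence
\[
 \Delta-1=\mO_*(\beta^{1/2}),\qquad \erw(\Delta-1)=\theta u+\mO(\beta).
\]
Let $E$ be the event $|\Delta-1|\leq1/2$. Its complement has probability $\mO(\beta^j)$ for
every $j$. Put $\lambda=\one_E/\Delta$. Both on and off $E$ we have
$\one_E-\lambda=\Delta-1+\mO(|\Delta-1|^2)$. Therefore
\begin{equation}\label{eq:lambda}
 \one_E=1+\mO_*(\beta),\qquad \lambda=1+\mO_*(\beta^{1/2}),\qquad
 \erw(\one_E-\lambda)=\theta u+\mO(\beta).
\end{equation}

\begin{lem}\label{lem:step}
Let $Y$ be a Hermitian matrix independent of $q$. Put
\[
 y=\|Y\|_{\HS},\qquad t=\tr(\Gamma Y),\qquad y_i=|Yf|+\beta^{1/2}y .
\]
Then
\begin{align}
 \one_E\tr(YD)&=\mO_*(\kappa^{-1/2}y_i),\label{eq:lin1}\\
 \erw\big[\one_E\tr(YD)\big]&=u\,(f^*Yf+\theta^2t)
   +\mO(\kappa^{-1/2}\beta^{1/2}y_i),\label{eq:lin2}\\
 \one_E\tr(YDYD)&=\mO_*(\kappa^{-1/2}y\,y_i),\label{eq:quad1}\\
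 \erw\big[\one_E\tr(YDYD)\big]&=\theta^2t^2+2t\,f^*Yf+\mO(\kappa^{-1/2}y_i^2).\label{eq:quad2}
\end{align}
\end{lem}

\begin{proof}
1. We use repeatedly that
\[
 |f^*Yf|\leq y_i\leq2y,\qquad |t|\leq2\kappa^{-1/2}y,\qquad \theta|t|\leq2y_i,\qquad
 \beta\leq\kappa^{-1/2}\beta^{1/2}.
\]
Let $\cG$ be the $2\times2$ matrix $V^*YV$. We have $|\tilde f-f|\leq2\beta$, and so
$|Y\tilde f|\leq2y_i$. By \eqref{eq:HW} and \eqref{eq:reg},
\begin{equation}\label{eq:G}
\begin{gathered}
 \cG_{11}=f^*Yf+\mO(\beta y_i),\qquad \cG_{12}=\mO_*(\kappa^{-1/2}y_i),\\
 \cG_{22}=t+\psi+\mO(\kappa^{-1/2}\beta y),\qquad \tr(Y\Gamma S)=t+\mO(\kappa^{-1/2}\beta y).
\end{gathered}
\end{equation}
Here $\cG_{11}$ does not depend on $q$, while $\cG_{12}$ and
$\psi=\cG_{22}-\erw\cG_{22}=\mO_*(y/\kappa)$ have mean zero.

2. By \eqref{eq:D},
\[
 \one_E\tr(YD)=\one_E\,\theta\tr(Y\Gamma S)
 +\lambda\Big((\gamma-1)\cG_{11}-\tilde\theta\cG_{22}-2\Rea\big((1+\zeta)\cG_{12}\big)\Big).
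\]
The variable $Z=\phi\,\cG_{11}-\tilde\theta\psi-2\Rea\cG_{12}$ has mean zero. Both $Z$ and
$uf^*Yf$ are $\mO_*(\kappa^{-1/2}y_i)$. Inserting \eqref{eq:small}, \eqref{eq:lambda} and
\eqref{eq:G}, we obtain
\[
 \one_E\tr(YD)=\theta t\,(\one_E-\lambda)+uf^*Yf+Z+\mO_*(\kappa^{-1/2}\beta^{1/2}y_i).
\]
The first term is $\mO_*(\kappa^{-1/2}\beta^{1/2}y)$, and its mean is
$u\theta^2t+\mO(\kappa^{-1/2}\beta y)$. Since $\beta^{1/2}y\leq y_i$, this proves
\eqref{eq:lin1} and \eqref{eq:lin2}.

3. Let $Y'=\theta Y\Gamma SY$, so that $\|Y'\|_{\HS}\leq2\beta y^2\leq2y_i^2$. By \eqref{eq:D},
\[
 \tr(YDYD)=\tr\big((\cC\cG)^2\big)+2\tr(Y'D)-\theta^2\tr\big((Y\Gamma S)^2\big).
\]
The last term is $\mO(\beta^2y^2)$, and \eqref{eq:lin1} applies to the middle one. So on $E$
both are $\mO_*(\kappa^{-1/2}y_i^2)$. Since $\cC\cG$ is a $2\times2$ matrix and
$\det\cC=-1/\Delta$,
\[
 \one_E\tr\big((\cC\cG)^2\big)=\one_E\big(\tr(\cC\cG)\big)^2
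 +2\lambda\big(\cG_{11}\cG_{22}-|\cG_{12}|^2\big).
\]
By \eqref{eq:lin1} and \eqref{eq:G}, $\one_E\tr(\cC\cG)=-\theta t+\mO_*(\kappa^{-1/2}y_i)$.
Using \eqref{eq:lambda} and \eqref{eq:G} once more, we arrive at
\[
 \one_E\tr(YDYD)=\theta^2t^2+2t\,f^*Yf+2\cG_{11}\psi+\mO_*(\kappa^{-1/2}y_i^2).
\]
Every term is $\mO_*(\kappa^{-1/2}y\,y_i)$, and $\cG_{11}\psi$ has mean zero. This proves
\eqref{eq:quad1} and \eqref{eq:quad2}.
\end{proof}

We shall sum these estimates over $i$. If $Y$ does not depend on $i$ and vanishes on
$\cK^\perp$, then \eqref{eq:frame} and \eqref{eq:reg} give
\begin{equation}\label{eq:sums}
 \sum_{i\in U}f_i^*Yf_i=\tr Y-\kappa t,\qquad \sum_{i\in U}y_i^2\leq6y^2,\qquad
 \sum_{i\in U}\beta_i^{1/2}y_i\leq4y .
\end{equation}

\subsection{Many steps}

\begin{lem}\label{lem:mart}
Let $(x_j)_{0\leq j\leq m}$, $m\leq n$, be a real process adapted to a filtration $(\cF_j)$,
with $x_0=0$ and increments $\xi_j=x_{j+1}-x_j$. Suppose that for some $\sigma>0$
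\[
 \erw(\xi_j|\cF_j)\leq\frac\sigma{m-j}\ \text{ on }\{x_j>0\},\qquad
 \erw(|\xi_j|^l|\cF_j)\leq\frac{C_l\sigma^l}{m-j}\ \text{ for all }l\geq2 .
\]
Then, for every fixed $\varepsilon'>0$, we have $\max_jx_j\leq n^{\varepsilon'}\sigma$ with
overwhelming probability.
\end{lem}

\begin{proof}
We may take $\sigma=1$. Let $\Lambda=1+\log n$ and $\Psi(x)=\Lambda^l+x_+^l$ with $l\geq3$. By
Taylor's formula,
\[
 \erw\big(\Psi(x_{j+1})-\Psi(x_j)\big|\cF_j\big)
 \leq\frac{C_l'}{m-j}\big((x_j)_+^{l-1}+(x_j)_+^{l-2}+1\big)
 \leq\frac{3C_l'}{(m-j)\Lambda}\Psi(x_j).
\]
Since $\sum_j(m-j)^{-1}\leq\Lambda$, we get $\erw\Psi(x_j)\leq\e^{3C_l'}\Lambda^l$ for all $j$.
Now use Markov's inequality with $l$ large, and a union bound over $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
1. Start from the initial state. At each step choose $i$ uniformly in $U$, independently of
$Q$. Let $\cF_j$ be generated by the first $j$ indices and the corresponding rows of $Q$. We
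follow the three quantities
\[
 \kappa u,\qquad I=\tr(B\Gamma),\qquad F=\tr(B\Gamma B\Gamma).
\]
Their initial values are $0$, $0$ and $F_0=\|\Gamma_0^{1/2}B\Gamma_0^{1/2}\|_{\HS}^2$. We may
assume $F_0>0$, since otherwise $B=0$. Call a state \emph{good} if it is regular and
\[
 |I|\leq F_0^{1/2},\qquad F\leq2F_0 .
\]
We stop the process when it reaches a state that is not good. We also stop it, without
performing the step, if the event $E$ fails. With overwhelming probability the second kind of
stop never occurs.

At a good state with $|U|=m-j$, let $\xi^{(i)}$ be the increment of one of the three quantities
when the index $i$ is chosen, multiplied by $\one_E$. The conditional mean of the increment is
$(m-j)^{-1}\sum_i\erw\xi^{(i)}$. If $\xi^{(i)}=\mO_*(r_i)$, its $l$-th absolute moment is at
most $C_l(m-j)^{-1}(\sum_ir_i^2)^{l/2}$ for $l\geq2$. So to apply Lemma \ref{lem:mart} we need
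to bound $\sum_i\erw\xi^{(i)}$ and $(\sum_ir_i^2)^{1/2}$.

2. \emph{The quantity $\kappa u$.} Here
$\xi^{(i)}=\one_E\big((\kappa-\theta_i)\tr(\Gamma D)-\theta_iu\big)$. Apply Lemma
\ref{lem:step} with $Y=\Gamma$, for which $y^2\leq2/\kappa$ and $\kappa t\leq1+u$. By
\eqref{eq:sums} and \eqref{eq:reg},
\[
 \sum_ir_i^2\leq C\Big(\kappa y^2+u^2\sum_i\theta_i^2\Big)\leq C,\qquad
 \sum_i\erw\xi^{(i)}=u\sum_i\big(\kappa f_i^*\Gamma f_i+\kappa t\theta_i^2-\theta_i\big)+\mO(1).
\]
By \eqref{eq:fGf}, each term of the last sum is at most
$\theta_i(1-\theta_i)+(1+u)\theta_i^2-\theta_i\leq|u|\theta_i$. Hence
\[
 \operatorname{sign}(u)\sum_i\erw\xi^{(i)}\leq\tfrac32\kappa u^2+\mO(1)\leq C .
\]
Lemma \ref{lem:mart} therefore applies to $\kappa u$ and to $-\kappa u$, with $\sigma=C$.

3. \emph{The quantity $I$.} Take $Y=\Gamma^{1/2}B\Gamma^{1/2}$, so that $y^2=F$ and $\tr Y=I$.
Then $\xi^{(i)}=\one_E\tr(YD)$. We get $\sum_ir_i^2\leq CF_0/\kappa$ and
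\[
 \sum_i\erw\xi^{(i)}=u\Big(I-\kappa t+t\sum_i\theta_i^2\Big)+\mO(\kappa^{-1/2}y)
 =\mO\big(\kappa^{-1/4}F_0^{1/2}\big),
\]
because $\kappa|t|\leq2\kappa^{1/2}y$ and $|u|\leq\kappa^{-3/4}$. Lemma \ref{lem:mart} applies
to $\pm I$ with $\sigma=Ck^{-1/4}F_0^{1/2}$.

4. \emph{The quantity $F$.} With the same $Y$,
\[
 \xi^{(i)}=\one_E\big(2\tr(Y^2D)+\tr(YDYD)\big).
\]
Since $\|Y^2\|_{\HS}\leq F$, \eqref{eq:lin1}, \eqref{eq:quad1} and \eqref{eq:sums} give
$\sum_ir_i^2\leq CF_0^2/\kappa$. We have $\tr Y^2=F$ and $0\leq\tr(\Gamma Y^2)\leq F/\kappa$.
So by \eqref{eq:lin2} the first term contributes
$\mO(|u|F+\kappa^{-1/2}F)=\mO(\kappa^{-1/2}F_0)$ to $\sum_i\erw\xi^{(i)}$. By \eqref{eq:quad2}
and \eqref{eq:sums}, the second term contributes, up to an error of the same size,
\[
 t^2\sum_i\theta_i^2+2t(I-\kappa t)\leq2tI-\frac{\kappa t^2}2\leq\frac{2I^2}\kappa
 \leq\frac{2F_0}\kappa .
\]
Thanks to the negative term $-2\kappa t^2$, no further information on $t$ is needed. Lemma
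\ref{lem:mart} applies to $F-F_0$ with $\sigma=Ck^{-1/2}F_0$.

5. Since $k\geq n^\varepsilon$, the following holds with overwhelming probability. The event
$E$ never fails, and every state reached satisfies
\[
 \kappa|u|\leq k^{1/5},\qquad |I|\leq k^{-1/20}F_0^{1/2},\qquad F\leq(1+k^{-1/4})F_0 .
\]
A state reached from a good one has $\dim\cK=k+|U|$ and $\kappa\geq k/2-1$. The first bound
then gives $|u|\leq\kappa^{-3/4}$, and \eqref{eq:dim} gives $\kappa\geq k/(1+u)\geq k/2$. So
this state is good as well, and the process runs until $U$ is empty.

In the final state $\cK=\ker(A+Q)$ and $\Gamma=\Pi/\kappa$. Moreover $\kappa=k/(1+u)\leq2k$ by
\eqref{eq:dim}. Thus $\|\Pi B\Pi\|_{\HS}=\kappa F^{1/2}\leq3kF_0^{1/2}$.
\end{proof}

\section{Eigenvectors of the perturbed matrix}\label{sec:PRM}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We may assume that $K\geq2$ and that $B$ is Hermitian. Put $k=\lceil n^{\varepsilon/2}\rceil$.
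In Steps 1 and 2 we fix $z\in\C$ with $M=M(z)\geq2k$. We delete $k$ deterministically chosen
rows from $A_z$ and from $Q$, and call the resulting matrices $A'$ and $Q'$. Let $\kappa_0$,
$\Gamma_0$ and $\Pi$ be associated with $A'$ and $Q'$ as in Proposition \ref{prop:kernel}.

The matrix $\Gamma'=(A'^*A'+M)^{-1}$ satisfies $0\leq\Gamma'-\Gamma_z\leq1/M$, and the
difference has rank at most $k$. So $1\leq\tr\Gamma'\leq1+k/M$. It follows that
\begin{equation}\label{eq:delete}
 \kappa_0\geq M,\qquad \Gamma_0\leq\Gamma',\qquad \|\Gamma_0-\Gamma_z\|_{\tr}\leq2k/M,\qquad
 \|\Gamma_0\|_{\HS}\leq M^{-1/2}.
\end{equation}

1. Delete the last $k$ rows, and apply Proposition \ref{prop:kernel} to $B-\tr(B\Gamma_0)$. This
matrix has norm at most $2\|B\|$. By \eqref{eq:delete}, with overwhelming probability every
unit vector $v\in\ker(A'+Q')$ satisfies
\begin{equation}\label{eq:fix1}
 |v^*Bv-\tr(B\Gamma_z)|\leq8k\|B\|M^{-1/2}.
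\end{equation}

2. For \eqref{eq:deloc} we choose the deleted rows depending on $x$. Suppose that $j<k$ rows
have been deleted. Let $a_i^*$ be the remaining rows of $A_z$, and put
\[
 \Gamma^{(j)}=\Big(\sum_ia_ia_i^*+M\Big)^{-1},\qquad \theta_i=1-a_i^*\Gamma^{(j)}a_i .
\]
As in \eqref{eq:frame} and \eqref{eq:dim},
\[
 \sum_i|x^*\Gamma^{(j)}a_i|^2\leq x^*\Gamma^{(j)}x,\qquad
 \sum_i\theta_i=M\tr\Gamma^{(j)}-j\geq M-k\geq k .
\]
Deleting row $i$ increases $x^*\Gamma^{(j)}x$ by $|x^*\Gamma^{(j)}a_i|^2/\theta_i$. For some $i$
this is at most $x^*\Gamma^{(j)}x/k$, and we delete that row. After $k$ steps,
\[
 x^*\Gamma_0x\leq x^*\Gamma'x\leq\e\,x^*\Gamma_zx .
\]
Now apply Proposition \ref{prop:kernel} to $B_x=xx^*-x^*\Gamma_0x$, for which
$\|\Gamma_0^{1/2}B_x\Gamma_0^{1/2}\|_{\HS}\leq2x^*\Gamma_0x$. With overwhelming probability,
every unit vector $v\in\ker(A'+Q')$ satisfies
\begin{equation}\label{eq:fix2}
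 |x^*v|^2\leq20k\,x^*\Gamma_zx .
\end{equation}

3. With overwhelming probability $\|Q\|\leq n^2$, and then all eigenvalues lie in the disc
$|z|\leq2\delta n^K$. Take a $\delta n^{-5K}$-net of this disc with $\mO(n^{12K})$ points. With
overwhelming probability, \eqref{eq:fix1}, \eqref{eq:fix2} and the conclusion of Lemma
\ref{lem:smin} hold at every net point where $M\geq2k$, for the corresponding choices of
deleted rows.

Let $v$ be a normalized eigenvector with eigenvalue $z$ and $M(z)\geq n^\varepsilon$. Let $z'$
be a nearest net point. Then
\[
 \|A_z^*A_z-A_{z'}^*A_{z'}\|=\mO(n^{-4K}).
\]
By \eqref{eq:M} and monotonicity, $M(z')=M(z)+\mO(n^{-4K})\geq2k$. Hence the quadratic forms
$\Gamma_{z'}$ and $\Gamma_z$ agree up to a factor $1+\mO(n^{-4K})$.

Furthermore $|(A_{z'}+Q)v|\leq n^{-5K}$. By Lemma \ref{lem:smin}, $v$ lies within distance
$\mO(n^{1/2-5K})$ of a unit vector in each of the two kernels constructed at $z'$. These errors
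are negligible, because $M(z)\leq n$ and $x^*\Gamma_zx\geq|x|^2/(10n^{2K})$. Since
$k=o(n^\varepsilon)$, the estimates \eqref{eq:que} and \eqref{eq:deloc} follow from
\eqref{eq:fix1} and \eqref{eq:fix2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:toep}]
Let $A=T_n(f)$ and $\delta=n^{-\gamma}$. Let $\widetilde A$ be the circulant matrix with symbol
$f$. Its eigenvalues are the values of $f$ at the $n$-th roots of unity, and it differs from
$A$ in a bounded number of rows. Hence, for every $M>0$,
\begin{equation}\label{eq:circ}
 \big\|(A_z^*A_z+M)^{-1}-(\widetilde A_z^*\widetilde A_z+M)^{-1}\big\|_{\tr}\leq C/M .
\end{equation}
Put $\eta=cn^{1-2\gamma}$ and $M_1=\eta^2/\delta^2=c^2n^{2-2\gamma}$. Suppose that
$\dist(z,f(S^1))\leq\eta$. Since $n\eta\to\infty$, we have $|f-z|\leq2\eta$ at $c_fn\eta$ or
more roots of unity, where $c_f>0$ depends only on $f$. So
\[
 \tr(\widetilde A_z^*\widetilde A_z+M_1)^{-1}\geq\frac{c_fn\delta^2}{5\eta}=\frac{c_f}{5c}\geq2
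\]
if $c$ is small. By \eqref{eq:circ}, $M(z)\geq M_1$ for large $n$.

A circulant matrix has constant diagonal. So \eqref{eq:circ} with $M=M(z)$ also gives
$\tr(\one_J\Gamma_z)=|J|/n+\mO(1/M(z))$. Apply \eqref{eq:que}, with a smaller $\varepsilon$, to
each of the at most $n^2$ projections $\one_J$.
\end{proof}

\section{Convergence of the semiclassical measures}\label{sec:WC}

\begin{proof}[Proof of Theorem \ref{thm:main}]
1. Apply Theorem \ref{thm:general} with $A=p_N$, $n=N^d$ and $D=2$. By the Borel--Cantelli
lemma, almost surely the following holds for every character $a=\e^{2\pi il\cdot\rho}$ and
every rational $\varepsilon\in(0,1)$: for all large $N$, the estimate \eqref{eq:que} with
$B=a_N$ is valid for all eigenvectors with $M(z)\geq n^\varepsilon$. We fix a realization with
this property. The rest of the proof is deterministic.

Let $z=z_N\to z_0$ be the eigenvalues of the vectors $v_N$, and use the notation of Section
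\ref{sec:trace}. Put $s=\delta^2M(z)$. When $s>0$, it is the unique solution of
$\delta^2\tr R(s)=1$, and $\Gamma_z=\delta^2R(s)$. Since $M(z)\leq N^d$, we have $s\to0$.

2. We bound $M(z)$ from below. Proposition \ref{prop:trace} at $s'=c\,\delta^2N^{d-1}$ gives
\[
 \delta^2\tr R(s')\geq(1+o(1))\,\frac{L(b_+)}{2c}>1
\]
if $c$ is small. Hence $M(z)\geq cN^{d-1}$. In particular $s\geq h^{K'}$ for some $K'$.

If $d=1$ and $\tau L(1)>1$, choose $\vartheta$ with $1/(\tau L(1))<\vartheta<1$. Proposition
\ref{prop:trace} gives $\delta^2\tr R(N^{-\vartheta})\to\vartheta\tau L(1)>1$. So
$M(z)\geq N^{-\vartheta}\delta^{-2}\geq N^{1-\vartheta}$ for large $N$.

In all cases $M(z)$ is bounded below by a positive power of $N$. By Step 1,
\begin{equation}\label{eq:reduce}
 v_N^*a_Nv_N-\tr(a_N\Gamma_z)\longrightarrow0
\end{equation}
for every character $a$. Since characters are quantized by unitary matrices, expanding in a
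Fourier series extends \eqref{eq:reduce} to all smooth $a$.

3. By Proposition \ref{prop:trace},
\[
 \tr(a_N\Gamma_z)=\alpha_NL(a)+\beta_NL(ab_+)+o(\alpha_N+\beta_N),
\]
where
\[
 \alpha_N=\pi\delta^2N^d\log\frac1{s+h},\qquad \beta_N=\pi\delta^2N^d\,\frac hs .
\]
Taking $a=1$ shows that these sequences are bounded, and that every limit point
$(\alpha,\beta)$ satisfies
\[
 \alpha L(1)+\beta L(b_+)=1 .
\]
Also $\alpha\leq\tau$, because $\log(1/h)\sim\log N$.

Suppose that $\beta>0$. Then $\beta_N/\alpha_N$ is bounded below along the subsequence. Since
$\log\frac1{s+h}\to\infty$, this forces $s=o(h)$. Hence $\alpha=\tau$, and so $\tau L(1)<1$.
Suppose instead that $\beta=0$. Then $\alpha=1/L(1)$, and so $\tau L(1)\geq1$.

The value of $\tau L(1)$ thus decides which case occurs. In both cases
$\alpha L+\beta b_+L=\mu_{z_0,\tau}$. Therefore $\tr(a_N\Gamma_z)\to\mu_{z_0,\tau}(a)$, and
\eqref{eq:reduce} completes the proof.
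\end{proof}

\appendix
\section{The smallest singular value of a rectangular matrix}\label{app}

The following argument is due to Tao and Vu \cite{TaVu10}.

\begin{lem}\label{lem:smin}
Let $A$ and $Q$ be as in Proposition \ref{prop:kernel}, and put $X=A+Q$. With overwhelming
probability,
\[
 \dist(v,\ker X)\leq n^{1/2}|Xv|\qquad\text{for all }v\in\C^n .
\]
\end{lem}

\begin{proof}
Let $\Pi_i$ be the orthogonal projection onto the orthogonal complement of the vectors
$a_l+q_l$, $l\neq i$. It is independent of $q_i$ and has rank $k_i>k$. Condition on $\Pi_i$ and
put $d_i=|\Pi_i(a_i+q_i)|$. By \eqref{eq:HW},
\[
 d_i^2=|\Pi_ia_i|^2+k_i+\mO_*\big(|\Pi_ia_i|+k_i^{1/2}\big).
\]
Since $k\geq n^\varepsilon$, with overwhelming probability $d_i\geq1$ for all $i$. Then $X$ has
full rank. The $i$-th diagonal entry of $(XX^*)^{-1}$ is $d_i^{-2}$, so
$\tr(XX^*)^{-1}\leq n$. Thus all nonzero singular values of $X$ are at least $n^{-1/2}$.
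\end{proof}

\end{document}
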